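\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{Assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\db}{\bar\partial}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title{Global regularity and soliton resolution for Ward's chiral model in $2+1$ dimensions with discrete spectrum of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cauchy problem for Ward's integrable chiral model, an energy-critical equation of wave map type on $\R^{1+2}$, and for the space-time monopole equation from which it arises. We represent the solution by a mixed $\db$-Riemann--Hilbert problem on the unit disc which is built directly from the initial data and is always solvable. It follows that, for every compact group, all smooth data generate global smooth solutions. No smallness, symmetry, decay or spectral condition is needed. For $SU(n)$-valued data which approach the identity like $|z|^{-\delta}$, $0<\delta<1$, we then carry out a $\db$ steepest descent analysis with poles of arbitrary order. In every timelike cone
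\[
\{(t,z)\in\R\times\C:\ |z|\le c|t|\},\qquad c<1,
\]
the solution is a finite superposition of exact rational Ward solitons, with an error $\mathcal O(|t|^{-\delta})$ in both the uniform and the energy norm. The uniform rate is sharp. Near and outside the light cone the solution is uniformly close to the identity, so that soliton resolution holds in $L^\infty(\R^2)$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns large solutions of the Cauchy problem for the Ward equation
\begin{align}
&(J^{-1}J_t)_t-(J^{-1}J_x)_x-(J^{-1}J_y)_y=[J^{-1}J_t,J^{-1}J_x],\label{ward}\\
&J|_{t=0}=J_0,\qquad J_t|_{t=0}=J_1,\label{data}
\end{align}
where $J$ maps $\R^{1+2}$ to a compact Lie group $G\subset U(n)$ with Lie algebra $\mathfrak g$. The conserved energy
\begin{equation}
\mathcal E(J)=\frac12\int_{\R^2}\operatorname{tr}\left(J_t^*J_t+J_x^*J_x+J_y^*J_y\right)dx\,dy
\end{equation}
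is invariant under the scaling of the equation. Equation (\ref{ward}) is a gauge-fixed form of the space-time monopole equation
\begin{equation}\label{mono}
D_t\phi=-F_{xy},\qquad F_{tx}=D_y\phi,\qquad F_{ty}=-D_x\phi
\end{equation}
for $\mathfrak g$-valued fields $A_t,A_x,A_y,\phi$. Here $D_a=\partial_a+A_a$, $F_{ab}=[D_a,D_b]$ and $D_a\phi=[D_a,\phi]$. System (\ref{mono}) is the hyperbolic Bogomolny equation, a reduction of the anti-self-dual Yang--Mills equation on $\R^{2,2}$.

An integrable model of this kind was found by Manakov and Zakharov \cite{MZ}. The form (\ref{ward}), which has a positive energy, was introduced by Ward in 1988 together with its multi-solitons \cite{Ward88}. Ward later discovered that eigenfunctions with a double pole describe lumps which scatter at right angles \cite{Ward95}. Solitons with higher-order poles were studied by Ioannidou \cite{Io} and Anand \cite{An}, and were constructed for all orders by Dai and Terng \cite{DT}.

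Without its right-hand side, (\ref{ward}) is the wave map equation. The two equations have the same energy and the same static solutions, the harmonic maps. Smooth wave maps into $S^2\subset SU(2)$ can blow up in finite time by concentrating a harmonic map \cite{RS}, so energy considerations do not decide whether large solutions of (\ref{ward}) are global. Global solutions with small data were obtained by inverse scattering by Villarroel \cite{Vi} and by Fokas and Ioannidou \cite{FI}. Dai, Terng and Uhlenbeck \cite{DTU} added solitons to such solutions by B\"acklund transformations. Wu \cite{Wu1,Wu2} treated non-small data under hypotheses on the scattering data. By PDE methods, Czubak \cite{Cz} and Bournaveas and Candy \cite{BC} proved local well-posedness of (\ref{mono}) in $H^s$, $s>1/4$, for small and large data respectively.

In one space dimension, long time asymptotics are obtained from Riemann--Hilbert (RH) problems by the method of Deift and Zhou \cite{DZ} and its $\db$ version \cite{MM}. This gives soliton resolution for generic data for the focusing nonlinear Schr\"odinger \cite{BJM}, sine-Gordon \cite{CLL} and massive Thirring \cite{HLQ} equations. For the Benjamin--Ono equation it was recently derived from an explicit formula \cite{GGM}. Wang, Chen and Fan \cite{WCF} extended \cite{BJM} to high-order discrete spectrum. They keep the entire principal part of the eigenfunction at a multiple pole in an exactly solvable model, renormalize by powers of Blaschke factors, retain only the poles whose velocities lie in a given cone, and control the remainder by small-norm RH and $\db$-problems.

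As far as we know, two basic questions about (\ref{ward}) have remained open. Is every solution with smooth data global? Does a general localized solution resolve into Ward solitons?

We answer both affirmatively. Theorem \ref{thm1} gives global regularity for (\ref{ward}) and (\ref{mono}) for all smooth data. Theorem \ref{thm2} shows, under a decay condition alone, that
\[
J=I+\sum_{|v_j|\le c}(S_j-I)+\mathcal O(|t|^{-\delta}),\qquad |z|\le c|t|,\quad c<1,
\]
where $S_j$ is a rational Ward soliton with velocity $v_j$ and a pole of any order. It also shows that $J-I$ is small in the rest of the plane when $c$ is close to $1$.

The asymptotic analysis carries the scheme of \cite{WCF} over to two space dimensions. Its starting point, however, cannot be the usual RH problem, because for large data the eigenfunction need not have boundary values on the continuous spectrum. We use instead a nonlinear version of Poisson's formula for the wave equation. This is a mixed $\db$-RH problem which involves no scattering data at all.

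Several earlier ideas enter this formula. Holomorphic discs carrying a Hermitian metric on their boundary appear in Mason's form \cite{Ma} of the twistor correspondence \cite{Ward89}. The boundary value problem on a single disc, and the use of curvature to estimate its solution, go back to Donaldson \cite{Do}. Normalizing eigenfunctions at a finite point to avoid spectral singularities is an idea of Zhou \cite{Zh} and of Bilman and Miller \cite{BM}. The spatial Lax operator has also been studied without smallness in tomography \cite{Es,BP}, but we do not use those results.

Section 2 contains the Lax pair and the discrete spectrum. In Section 3 we formulate the mixed $\db$-RH problem and prove global regularity. Section 4 constructs the soliton attached to a pole of arbitrary order. In Section 5 we decompose the mixed problem in timelike cones and estimate it near the light cone. Section 6 assembles the asymptotics.

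\section{The Lax pair and spectral analysis}

We write $z=x+iy$ and $\jp z=(1+|z|^2)^{1/2}$. The spectral parameter $\zeta$ lies in the closed unit disc $\overline\D=\D\cup\T$, and $\db=\partial/\partial\bar\zeta$. The symbol $\nabla$ stands for $(\partial_t,\partial_x,\partial_y)$, and $|\cdot|$ is the operator norm on matrices.

Put $D_z=\frac12(D_x-iD_y)=\partial_z+A_z$ and $D_{\bar z}=\frac12(D_x+iD_y)=\partial_{\bar z}+A_{\bar z}$. The Lax pair is \cite{Ward89,DTU}
\begin{equation}\label{lax}
M=D_t-i\phi+2\zeta D_z,\qquad K=2D_{\bar z}+\zeta(D_t+i\phi).
\end{equation}
With $e_0=D_t\phi+F_{xy}$, $e_1=F_{tx}-D_y\phi$ and $e_2=F_{ty}+D_x\phi$, one has
\[
[M,K]=(e_1+ie_2)+2i\zeta e_0-\zeta^2(e_1-ie_2).
\]
Thus (\ref{mono}) holds if and only if $[M,K]=0$ for all $\zeta$. The spatial operator is
\begin{equation}\label{Lop}
L=\tfrac12(K-\zeta M)=X+A_{\bar z}+i\zeta\phi-\zeta^2A_z,\qquad X=\partial_{\bar z}-\zeta^2\partial_z .
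\end{equation}
If $J$ is unitary and
\begin{equation}\label{gauge}
A_t=A_x=\tfrac12J^{-1}(J_t+J_x),\qquad A_y=\phi=\tfrac12J^{-1}J_y,
\end{equation}
then $e_0=e_2=0$ identically, and $e_1=0$ is (\ref{ward}).

The right-hand side of (\ref{ward}) is orthogonal to $J^{-1}J_t$, so the local energy identity is the same as for wave maps. Integrating it over truncated light cones in both time directions shows that $\mathcal E$ is conserved for every smooth solution with finite initial energy.

\begin{lemma}\label{dress}
Let $M=\partial_t+2\zeta\partial_z+\alpha$ and $K=2\partial_{\bar z}+\zeta\partial_t+\beta$ commute, where the matrices $\alpha,\beta$ are smooth on $\R^{1+2}\times\overline\D$ and holomorphic in $\zeta$. Suppose that the formal adjoint satisfies $M^*=-\bar\zeta K$ for $\zeta\in\T$. Then $M,K$ have the form (\ref{lax}) for a smooth $\mathfrak u(n)$-valued solution of (\ref{mono}).

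If also $\alpha|_{\zeta=-1}=0$, and $M|_{\zeta=1}$ annihilates $J^{-1}$ for a smooth unitary $J$, then (\ref{gauge}) holds and $J$ solves (\ref{ward}).
\end{lemma}
\begin{proof}
On $\T$ we have $\beta=-\zeta\alpha^*$. Comparing Fourier coefficients gives $\alpha=\alpha_0+\zeta\alpha_1$ and $\beta=-\alpha_1^*-\zeta\alpha_0^*$. Writing $\alpha_0=A_t-i\phi$ and $\alpha_1=A_x-iA_y$ with skew-Hermitian fields yields (\ref{lax}). The two additional conditions say that $\alpha_0=\alpha_1$ and $\alpha_0+\alpha_1=J^{-1}(J_t+J_x-iJ_y)$, which is (\ref{gauge}).
\end{proof}

We denote the initial potential of $L$ by
\begin{equation}\label{q}
q(z,\zeta)=\left(A_{\bar z}+i\zeta\phi-\zeta^2A_z\right)\big|_{t=0}.
\end{equation}
Since $A_{\bar z}^*=-A_z$, it satisfies $q^*=\bar\zeta^2q$ on $\T$. For the data (\ref{data}), the initial fields are defined by (\ref{gauge}), and
\begin{equation}\label{qward}
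q=\tfrac12(1+\zeta)\left[(1-\zeta)A_x+i(1+\zeta)\phi\right]\big|_{t=0}.
\end{equation}

The following condition is in force in the rest of this section and in Sections 4--6. It is not used in Section 3.

\begin{Assumption}\label{ass}
The data are smooth, $G=SU(n)$, and for some $0<\delta<1$,
\[
|\nabla^k(J_0-I)|\lesssim\jp z^{-k-\delta}\quad(k=0,1,2),\qquad |\nabla^kJ_1|\lesssim\jp z^{-k-1-\delta}\quad(k=0,1).
\]
\end{Assumption}

Implicit constants may depend on the data. By (\ref{qward}),
\begin{equation}\label{qdecay}
|q|\lesssim|1+\zeta|\jp z^{-1-\delta},\qquad|\nabla q|\lesssim\jp z^{-2-\delta}.
\end{equation}

\begin{proposition}\label{eig}
There are a set $\mathcal Z\subset\D$ with no accumulation point in $\D$ and a smooth function $m:\C\times(\D\setminus\mathcal Z)\to SL(n,\C)$, holomorphic in $\zeta$, such that
\begin{itemize}
\item[(a)] $(X+q)m=0$;
\item[(b)] $|m-I|\lesssim\jp z^{-\delta}$ and $|\nabla m|\lesssim\jp z^{-1-\delta}$, locally uniformly in $\zeta\in\D\setminus\mathcal Z$;
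\item[(c)] $m$ and $m^{-1}$ are meromorphic on $\D$ with values in the bounded continuous functions of $z$, and $\mathcal Z$ is the set of poles of $m$.
\end{itemize}
\end{proposition}
\begin{proof}
For $\zeta\in\D$ and $w=z+\zeta^2\bar z$ we have $X=(1-|\zeta|^4)\partial_{\bar w}$. So $X$ is elliptic, with fundamental solution $1/(\pi w)$. We solve $(1+\mathcal C_\zeta)m=I$ in the space of bounded continuous functions, where
\[
\mathcal C_\zeta f(z)=\frac1\pi\iint_{\C}\frac{q(z',\zeta)f(z')}{z-z'+\zeta^2(\bar z-\bar z')}\,d^2z'.
\]
By (\ref{qdecay}), $|\mathcal C_\zeta f|\lesssim\jp z^{-\delta}\|f\|_\infty$ locally uniformly in $\zeta$. Together with local elliptic regularity, this shows that $\mathcal C_\zeta$ is a holomorphic family of compact operators.

For real $\zeta\in(-1,0)$ we have $|z+\zeta^2\bar z|\ge(1+\zeta)^{1/2}|xy|^{1/2}$. Since $\jp z^{-1-\delta}\le(\jp x\jp y)^{-(1+\delta)/2}$, it follows that $\|\mathcal C_\zeta\|\lesssim(1+\zeta)^{1/2}$. Hence $1+\mathcal C_\zeta$ is invertible for some $\zeta$, and $m$ is meromorphic by the analytic Fredholm theorem.

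This gives (a) and the first bound in (b). Smoothness follows from ellipticity in $z$ and holomorphy in $\zeta$. For large $|z|$, rescale the disc with centre $z$ and radius $|z|/2$ to unit size. The rescaled potential is $\mathcal O(|z|^{-\delta})$ in $C^1$, so interior estimates for $X(m-I)=-qm$ give the second bound in (b). Finally, $\operatorname{tr}q=0$ implies $X\det m=0$, and so $\det m=1$ by Liouville's theorem. Thus $m^{-1}$ is the adjugate of $m$, which completes (c).
\end{proof}

We call $\mathcal Z$ the discrete spectrum. Its points may be poles of any order, and they may accumulate on $\T$.

\section{The mixed $\db$-RH problem and global solutions}

\subsection{Solvability and small-norm estimates}

\noindent\textbf{RHP1}. Given a smooth $n\times n$ matrix $W$ on $\overline\D$, determine a smooth $N:\overline\D\to GL(n,\C)$ such that
\begin{itemize}
\item[(a)] $\db N=-NW$ in $\D$;
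\item[(b)] $N^*N=I$ on $\T$;
\item[(c)] $N(-1)=I$.
\end{itemize}

The next statement is essentially known \cite{Do,PS}.

\begin{proposition}\label{solv}
RHP1 has exactly one solution. If $W$ is jointly smooth in $\zeta$ and some real parameters, then so is $N$.
\end{proposition}
\begin{proof}
The quotient $N_1N_2^{-1}$ of two $C^1$ solutions is holomorphic and invertible in $\D$ and unitary on $\T$. By reflection and Liouville's theorem it is constant, hence equal to $I$.

Extend $W$ smoothly to $\C$. Invertible solutions of (a) exist on small discs by a Neumann series. Their quotients define a holomorphic vector bundle on $\C$, which is trivial \cite[\S30]{Fo}. Hence (a) has a smooth invertible solution $Y$ on $\C$. Every smooth loop in $GL(n,\C)$ is a product $uh$, where $u$ is a smooth unitary loop and $h$ extends to a smooth invertible function on $\overline\D$, holomorphic in $\D$ \cite[Theorem 8.1.1]{PS}. Factor $Y^{-1}|_\T=uh$. Then $N=u(-1)hY$ solves RHP1.

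For the dependence on parameters, consider the smooth map
\[
N\mapsto\left(N^{-1}\db N,\ N^*N|_\T,\ (N-N^*)(-1)\right)
\]
from the invertible elements of $C^{k+1,1/2}(\overline\D)$ to
$C^{k,1/2}(\overline\D)\times C^{k+1,1/2}(\T;i\mathfrak u(n))\times\mathfrak u(n)$. At a solution of RHP1, its derivative in the direction $fN$ is
\[
\left(N^{-1}(\db f)N,\ N^*(f+f^*)N|_\T,\ (f-f^*)(-1)\right).
\]
Expand $f$ in a basis of Hermitian matrices. Inverting the derivative then amounts to recovering scalar functions from their $\db$-derivative, their real part on $\T$ and their imaginary part at one point. This is the classical Schwarz problem, which is uniquely solvable in these H\"older spaces. The inverse function theorem now applies for every $k$. It produces the solution of RHP1, because the only unitary Hermitian matrix near $I$ is $I$.
\end{proof}

Define
\[
\|W\|_*=\sup_{\zeta\in\C}\iint_\D\frac{|W(\zeta')|}{|\zeta-\zeta'|}\,d^2\zeta'\le2\pi\|W\|_\infty.
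\]

\begin{lemma}\label{small}
If $\|W\|_*\le1/4$, then $\|N^{\pm1}-I\|_\infty\le4\|W\|_*$. If moreover a dot denotes the derivative in a real parameter, then $\|\dot NN^{-1}\|_\infty\le8\|\dot W\|_*$.
\end{lemma}
\begin{proof}
Extend $N$ continuously to the Riemann sphere by $N(\zeta)=(N(1/\bar\zeta)^*)^{-1}$. Then (a) holds on $\C$, with $W(\zeta)=\bar\zeta^{-2}W(1/\bar\zeta)^*$ for $|\zeta|>1$. Substitute $\zeta'=1/\bar\eta$ and use
\[
\frac1{\bar\eta(1-\bar\eta\zeta)}=\frac1{\bar\eta}+\frac1{\zeta^{-1}-\bar\eta}.
\]
This shows that the exterior of $\D$ contributes at most $2\|W\|_*$ to the integral of $|W(\zeta')|/|\zeta-\zeta'|$. The Cauchy--Green formula and (c) therefore give
\[
\sup|N-I|\le\tfrac6\pi\|W\|_*\sup|N|,
\]
with suprema over the sphere. Hence $\sup|N|\le2$, and the first claim follows.

The function $f=\dot NN^{-1}$ satisfies $\db f=-N\dot WN^{-1}$, is skew-Hermitian on $\T$, and vanishes at $-1$. Extend it by $f(\zeta)=-f(1/\bar\zeta)^*$ and argue in the same way.
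\end{proof}

\subsection{Reconstruction of the solution}

To each $\zeta\in\overline\D$ we attach a velocity and a weight,
\begin{equation}\label{vel}
v=v(\zeta)=\frac{2\zeta}{1+|\zeta|^2},\qquad\kappa=\frac2{(1+|\zeta|^2)^2}.
\end{equation}
The map $v$ is a homeomorphism of $\overline\D$ and a diffeomorphism of $\D$. It satisfies
\begin{equation}\label{vid}
v+\zeta^2\bar v=2\zeta,\qquad\db\bar v=\kappa,\qquad\db v=-\zeta^2\kappa.
\end{equation}
The line with velocity $v$ through $(t,z)$ meets the initial plane at $Z=z-tv(\zeta)$. By (\ref{vid}), every smooth $f(z,\zeta)$ which is holomorphic in $\zeta$ obeys
\begin{equation}\label{chain}
\db\,[f(Z,\zeta)]=-t\kappa\,(Xf)(Z,\zeta).
\end{equation}
From now on, $N=N(\zeta;t,z)$ is the solution of RHP1 with
\begin{equation}\label{W}
W=t\kappa Q,\qquad Q=q(z-tv(\zeta),\zeta).
\end{equation}

\begin{theorem}\label{thm1}
Let $G\subset U(n)$ be a compact Lie group.
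\begin{itemize}
\item[(a)] For all smooth $A_x,A_y,\phi:\R^2\to\mathfrak g$, equation (\ref{mono}) has a unique smooth $\mathfrak g$-valued solution on $\R^{1+2}$ with these initial values and with $A_t=0$.
\item[(b)] For all smooth $J_0:\R^2\to G$ and $J_1$ with $J_0^{-1}J_1\in\mathfrak g$, the problem (\ref{ward})--(\ref{data}) has a unique smooth solution $J:\R^{1+2}\to G$. It is given by
\begin{equation}\label{formula}
J(t,z)=J_0(z-t)\,N(1;t,z)^{-1}.
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
By Proposition \ref{solv}, $N$ is smooth on $\overline\D\times\R^{1+2}$. Let $T=\partial_t+v\partial_z+\bar v\partial_{\bar z}$ and $L_0=X+Q$. Since $TQ=0$, formulas (\ref{vid}) and (\ref{chain}) give
\[
[T,L_0]=0,\qquad[\db-W,L_0]=\db Q+XW=0,\qquad[\db-W,T]=\kappa X+TW=\kappa L_0.
\]
It follows that the operators
\begin{align*}
M_0&=T-\bar vL_0=\partial_t+2\zeta\partial_z-\bar vQ,\\
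K_0&=\zeta M_0+2L_0=2\partial_{\bar z}+\zeta\partial_t+(2-\zeta\bar v)Q
\end{align*}
commute with each other and with $\db-W$. On $\T$ we have $v=\zeta$ and $Q^*=\bar\zeta^2Q$, so that $M_0^*=-\bar\zeta K_0$.

Set $M=NM_0N^{-1}$ and $K=NK_0N^{-1}$. These operators commute with each other and with $N(\db-W)N^{-1}=\db$. Their coefficients are therefore holomorphic in $\zeta$. As $N$ is unitary on $\T$, we have $M^*=-\bar\zeta K$ there. Lemma \ref{dress} gives a global smooth $\mathfrak u(n)$-valued solution of (\ref{mono}). At $t=0$ we have $W=0$ and $N=I$. Since $L=NL_0N^{-1}$ contains no time derivative, $L|_{t=0}=X+q$, so the initial data are attained.

The gauge transformation defined by $(\partial_t+A_t)g=0$, $g|_{t=0}=I$, makes $A_t=0$. In this gauge (\ref{mono}) is the symmetric hyperbolic system
\begin{gather*}
\partial_t\phi=\partial_yA_x-\partial_xA_y-[A_x,A_y],\\
\partial_tA_x=\partial_y\phi+[A_y,\phi],\qquad\partial_tA_y=-\partial_x\phi-[A_x,\phi].
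\end{gather*}
The energy inequality in light cones, applied to the difference of two solutions, gives uniqueness. Applied to the components orthogonal to $\mathfrak g$, it shows that these vanish. This proves (a).

In case (b), return to the original gauge. At $\zeta=-1$ we have $N=I$, and $Q=0$ by (\ref{qward}). Hence $\alpha|_{\zeta=-1}=0$. At $\zeta=1$ we have $T=\partial_t+\partial_x$ and $L_0=i\partial_y+i(J_0^{-1}\partial_yJ_0)(z-t)$, and both annihilate $J_0(z-t)^{-1}$. So $M|_{\zeta=1}$ annihilates $N(1)J_0(z-t)^{-1}$. By Lemma \ref{dress}, the function (\ref{formula}) solves (\ref{ward}). It equals $J_0$ at $t=0$, and (\ref{gauge}) shows that $J_t=J_1$ there. Uniqueness is classical, since (\ref{ward}) is a semilinear wave equation.

It remains to see that $J\in G$. At $\zeta=\pm1$ we have $NTN^{-1}=\frac12(M\pm K)=D_t\pm D_x$. Thus $N(\pm1)$ is the parallel transport along the segment from $(0,z\mp t)$ to $(t,z)$. The product $N(1)^{-1}N(-1)=N(1)^{-1}$ is unchanged by gauge transformations which are trivial at $t=0$. Computing it in the gauge of part (a) shows that it belongs to $G$.
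\end{proof}

\section{The RH problem with high-order poles}

We now impose Assumption \ref{ass}. The function
\[
\mu(\zeta;t,z)=m(z-tv(\zeta),\zeta)
\]
is not analytic in $\zeta$. By (\ref{chain}) and Proposition \ref{eig}, on $\D\setminus\mathcal Z$ it satisfies
\begin{equation}\label{mu}
\db\mu=W\mu,\qquad M_0\mu=K_0\mu=0.
\end{equation}
Fix $\zeta_*\in\D$, put $v_*=v(\zeta_*)$, and introduce the Blaschke factor
\[
\lambda=\frac{\zeta-\zeta_*}{1-\bar\zeta_*\zeta}.
\]
Choose an integer $p\ge0$ such that $\lambda^pm^{\pm1}$ are bounded near $\zeta_*$, uniformly in $z$. Condition (c) below replaces the conditions on Laurent coefficients used in \cite{WCF}. It has the same form for poles of every order.

\medskip
\noindent\textbf{RHP2}. Determine a matrix function $B=B(\zeta;t,z)$ such that
\begin{itemize}
\item[(a)] $B$ is continuous and invertible on $\overline\D\setminus\{\zeta_*\}$ and holomorphic in $\D\setminus\{\zeta_*\}$;
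\item[(b)] $B^*B=I$ on $\T$, and $B(-1)=I$;
\item[(c)] $B\mu^{-1}$ and $\mu B^{-1}$ are bounded near $\zeta_*$.
\end{itemize}

If $\zeta_*\notin\mathcal Z$, then $B=I$ is a solution.

\subsection{Continuous extensions and the soliton model}

We call $\mathcal R$ an \emph{extension} of $\mu$ if it is smooth and invertible on $\overline\D\setminus\{\zeta_*\}$, equals $\mu$ near $\zeta_*$, and equals $I$ near $\T$.

\begin{proposition}\label{model}
RHP2 has a unique solution. It has the form
\begin{equation}\label{laurent}
B=\sum_{k=-p}^pB_k(t,z)\lambda^k,\qquad B^{-1}=\sum_{k=-p}^pB_k(t,z)^*\lambda^{-k},
\end{equation}
with $B_k$ smooth and $|B_k|\le1$. The function $S_*=B(1)^{-1}$ is a smooth $SU(n)$-valued solution of (\ref{ward}), and its Lax operators annihilate $B$.
\end{proposition}
\begin{proof}
By (c), the quotient $B_1B_2^{-1}$ of two solutions and its inverse have removable singularities at $\zeta_*$. Uniqueness follows as in Proposition \ref{solv}.

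Since $SL(n,\C)$ is connected and simply connected, an extension $\mathcal R_0$ of $\mu_0=\mu(\cdot;t_0,z_0)$ exists at each point $(t_0,z_0)$. Let $\chi_0$ be a cutoff equal to $1$ near $\zeta_*$ and supported where $\mathcal R_0=\mu_0$. For nearby $(t,z)$, the function $\mathcal R=\mathcal R_0+\chi_0(\mu-\mu_0)$ is an extension depending smoothly on $(t,z)$.

For any extension, $\widetilde W=(\db\mathcal R)\mathcal R^{-1}$ equals $W$ near $\zeta_*$ by (\ref{mu}). It is therefore smooth on all of $\overline\D$, whatever the order of the pole. If $\widetilde N$ solves RHP1 with coefficient $\widetilde W$, then
\begin{equation}\label{BNR}
B=\widetilde N\mathcal R
\end{equation}
solves RHP2. In particular $B$ is smooth in $(t,z)$. The functions $\lambda^pB^{\pm1}$ are holomorphic in $\D$, and $B^{-1}=B^*$ on $\T$. Expanding in Fourier series in $\lambda\in\T$ gives (\ref{laurent}) and $|B_k|\le1$. Since $\det\mu=1$, the uniqueness argument applied to $\det B$ gives $\det B=1$.

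The operators $B(\partial_t+2\zeta\partial_z)B^{-1}$ and $B(2\partial_{\bar z}+\zeta\partial_t)B^{-1}$ commute, annihilate $B$, and have holomorphic coefficients away from $\zeta_*$. Near $\zeta_*$ they equal $\widetilde NM_0\widetilde N^{-1}$ and $\widetilde NK_0\widetilde N^{-1}$ by (\ref{mu}), so the singularity is removable. The remaining hypotheses of Lemma \ref{dress}, with $J=S_*$, follow from (b).
\end{proof}

For estimates we use an explicit extension. Take $\rho>0$ such that the disc $|\zeta-\zeta_*|\le2\rho$ lies in $\D$ and contains no point of $\mathcal Z\setminus\{\zeta_*\}$. Let $\chi$ be a smooth cutoff supported in this disc and equal to $1$ for $|\zeta-\zeta_*|\le\rho$. Set
\begin{equation}\label{R}
\mathcal R=I+\chi(\mu-I).
\end{equation}
By Proposition \ref{eig}(b), this is an extension as soon as $|Z|$ is large throughout the annulus $\rho\le|\zeta-\zeta_*|\le2\rho$.

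\begin{proposition}\label{local}
Let $\ell=|z-tv_*|$ and $\Xi=\sum_k|\nabla B_k|$.
\begin{itemize}
\item[(a)] For each $\epsilon>0$, if $\ell\ge\epsilon|t|$ and $\ell$ is large enough, then
\[
|S_*-I|\le\sup_{\T}|B-I|\lesssim_\epsilon\ell^{-\delta},\qquad|\nabla S_*|\lesssim_\epsilon\ell^{-1-\delta}.
\]
\item[(b)] $\mathcal E(S_*)<\infty$ and $\sup_t\|\Xi(t,\cdot)\|_{L^2(\R^2)}<\infty$.
\item[(c)] If $\zeta_*\in\mathcal Z$, then $S_*$ is not constant.
\end{itemize}
\end{proposition}
\begin{proof}
(a) Take $\rho$ so small that $|v-v_*|\le\epsilon/2$ on the support of $\chi$. There $|Z|\ge\ell/2$. For the extension (\ref{R}), the coefficient $\widetilde W$ equals $W$ on the inner disc, equals $[(\db\chi)(\mu-I)+\chi W\mu]\mathcal R^{-1}$ on the annulus, and vanishes elsewhere. Since $|t|\le\ell/\epsilon$, Proposition \ref{eig}(b) and (\ref{qdecay}) give $|\widetilde W|\lesssim\ell^{-\delta}$ and $|\nabla\widetilde W|\lesssim\ell^{-1-\delta}$. As $B=\widetilde N$ on $\T$, the claim follows from Lemma \ref{small}.

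(b) By (a) the energy is finite at $t=0$, and it is conserved. Fix $\zeta\in\D\setminus\{\zeta_*\}$. Then $B(\zeta)$ is bounded, and the Lax equations together with (\ref{gauge}) give
\[
|XB|+|(\partial_t+2\zeta\partial_z)B|\lesssim|\nabla S_*|.
\]
By Plancherel's theorem, $\|f_x\|_2+\|f_y\|_2\lesssim\|Xf\|_2$ for compactly supported $f$. Apply this to $f=\varphi(z/R)B$, where $\varphi$ is a cutoff equal to $1$ near $0$. In two dimensions the gradient of $\varphi(z/R)$ has $L^2$ norm independent of $R$. Letting $R\to\infty$, we get
\[
\|\nabla B(\zeta;t,\cdot)\|_2\lesssim1+\mathcal E(S_*)^{1/2}.
\]
The $B_k$ are fixed linear combinations of the values of $B$ at $2p+1$ such points $\zeta$. This proves (b).

(c) If $S_*$ is constant, then $XB=0$. By (a) and (\ref{laurent}), $B\to I$ as $z\to\infty$, so $B=I$ by Liouville's theorem. Condition (c) of RHP2 at $t=0$ then says that $m$ has no pole at $\zeta_*$.
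\end{proof}

\subsection{Rationality of the model}

A finite-energy solution whose eigenfunction is rational in $\zeta$ is a \emph{Ward soliton}. Thus $S_*$ is a Ward soliton, and it travels with velocity $v_*$ in the sense of Proposition \ref{local}(a). The next result shows that it is also algebraic, like the examples in \cite{Ward88,Ward95,Io,An,DT}. The proof uses the Grassmannian model of the loop group \cite{PS}.

\begin{proposition}\label{rat}
The entries of $S_*$ are rational functions of $(t,x,y)$.
\end{proposition}
\begin{proof}
Cut $q$ off smoothly to a small disc, or to the exterior of a large disc, in the $z$-plane. For $\zeta$ near $\zeta_*$ the corresponding operator $\mathcal C_\zeta$ has small norm. Hence, near each point of $\C\cup\{\infty\}$, there is a solution $\Phi$ of $(X+q)\Phi=0$ which is holomorphic in $\zeta$, with $\Phi^{\pm1}$ bounded.

The matrix $h=m^{-1}\Phi$ is annihilated by $X$ and $\db$. So $h=h(w,\zeta)$ is holomorphic in $w=z+\zeta^2\bar z$ and $\zeta\ne\zeta_*$. The functions $\lambda^ph^{\pm1}$ and $(\det h)^{\pm1}$ are bounded, and so they extend holomorphically across $\zeta=\zeta_*$ and $w=\infty$.

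Let $\mathcal H$ be the space of germs at $\zeta_*$ of holomorphic $\C^n$-valued functions. Then
\[
\Lambda(w)=h(w,\cdot)\mathcal H/\lambda^p\mathcal H\ \subset\ V=\lambda^{-p}\mathcal H/\lambda^p\mathcal H
\]
has constant dimension $np$ and does not depend on the choice of $\Phi$. Thus $\Lambda$ is a holomorphic map from the Riemann sphere to a Grassmannian, and it is rational. Outside a finite set of $w$, it has a basis $f_i(w,\zeta)$ of Laurent polynomials in $\lambda$ with coefficients rational in $w$. There the functions $h^{-1}f_i$ are holomorphic. Modulo $\lambda^p$, the columns of $h$ are combinations of the $f_i$ with coefficients holomorphic in $w$.

Now substitute
\[
w(\zeta)=Z+\zeta^2\bar Z=z-2t\zeta+\zeta^2\bar z.
\]
The meromorphic matrix $Bh(w(\zeta),\zeta)=B\mu^{-1}\Phi(Z,\zeta)$ is bounded near $\zeta_*$ together with its inverse. Hence $B^{-1}\mathcal H=h(w(\cdot),\cdot)\mathcal H$. For $(t,z)$ in a dense open set, the image of this space in $V$ is spanned by $\lambda^kf_i(w(\zeta),\zeta)$, $0\le k<2p$. These vectors are rational in $(t,x,y)$.

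Let $H^2$ be the Hardy space in the variable $\lambda$. We have shown that the orthogonal projection $\Pi$ of $L^2(\T;\C^n)$ onto $B^{-1}H^2\supset\lambda^pH^2$ is rational in $(t,x,y)$. The operator $\Pi-\lambda\Pi\lambda^{-1}$ has integral kernel $B(\zeta)^{-1}B(\zeta')$, whose value at $(\zeta,\zeta')=(1,-1)$ is $S_*$.
\end{proof}

\section{Decomposition of the mixed $\db$-RH problem}

\subsection{The $\db$-problem for the error in a timelike cone}

Fix $\zeta_*$ and $\rho$ as in (\ref{R}). Choose $\epsilon_*>0$ such that $|v(\zeta)-v_*|\ge2\epsilon_*$ for all $\zeta\in\overline\D$ with $|\zeta-\zeta_*|\ge\rho$. Define
\[
\mathcal S_*(t)=\{z:\ |z-tv_*|\le\epsilon_*|t|\}.
\]

\begin{proposition}\label{cone}
As $|t|\to\infty$,
\[
\|J-S_*\|_{L^\infty(\mathcal S_*(t))}+\|\nabla(J-S_*)\|_{L^2(\mathcal S_*(t))}=\mathcal O(|t|^{-\delta}).
\]
\end{proposition}
\begin{proof}
For $z\in\mathcal S_*(t)$ and $|\zeta-\zeta_*|\ge\rho$ we have $|Z|\ge\epsilon_*|t|$. So (\ref{R}) is an extension for large $|t|$. By (\ref{BNR}), the error function
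\[
E=N\mathcal RB^{-1}=N\widetilde N^{-1}
\]
is smooth and invertible on $\overline\D$. By (\ref{mu}), it solves RHP1 with coefficient
\begin{equation}\label{WE}
W^E=B\mathcal R^{-1}(W\mathcal R-\db\mathcal R)B^{-1}=B\mathcal R^{-1}\left[(1-\chi)W-(\db\chi)(\mu-I)\right]B^{-1}.
\end{equation}
This vanishes for $|\zeta-\zeta_*|<\rho$. On the rest of the disc, (\ref{laurent}) gives $|B^{\pm1}|\lesssim1$ and $|\nabla B^{\pm1}|\lesssim\Xi$. There $\mathcal R-I$ and the bracket in (\ref{WE}) are $\mathcal O(|t|^{-\delta})$, with gradients $\mathcal O(|t|^{-1-\delta})$, by (\ref{qdecay}) and Proposition \ref{eig}(b). Lemma \ref{small} yields
\[
|E(1)-I|\lesssim|t|^{-\delta},\qquad|\nabla E(1)|\lesssim|t|^{-1-\delta}+|t|^{-\delta}\,\Xi.
\]
Formula (\ref{formula}) becomes $J=J_0(z-t)\,S_*\,E(1)^{-1}$, and $|z-t|\ge\epsilon_*|t|$. Therefore
\[
|J-S_*|\lesssim|t|^{-\delta},\qquad|\nabla(J-S_*)|\lesssim|t|^{-1-\delta}+|t|^{-\delta}\,\Xi.
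\]
The area of $\mathcal S_*(t)$ is $\mathcal O(t^2)$, so Proposition \ref{local}(b) finishes the proof.
\end{proof}

\subsection{The region near and outside the light cone}

In this region $W$ concentrates near $\T$, where nothing is known about $m$. We work directly with RHP1.

\begin{lemma}\label{curv}
Let $\mathcal F=\partial_\zeta W+\db W^*+[W^*,W]$. Let $\Gamma$ be the lower half of $\T$, and let $\omega(\zeta)$ be its harmonic measure in $\D$. Then
\[
|N(1)-I|\le2\int_\Gamma|W|\,d\theta+2\iint_\D\omega\,|\mathcal F|\,d^2\zeta.
\]
\end{lemma}
\begin{proof}
For a constant unit vector $e$, the vector $\psi=N^{-1}e$ solves $\db\psi=W\psi$. Put $\psi'=(\partial_\zeta+W^*)\psi$. Then
\[
\partial_\zeta|\psi|^2=\psi^*\psi',\qquad\db\partial_\zeta|\psi|^2=\psi^*\mathcal F\psi+|\psi'|^2.
\]
By the Cauchy--Schwarz inequality, $\Delta\log|\psi|^2\ge-4|\mathcal F|$. The same holds for $\psi=N^{\mathsf T}e$, for which $W$ and $\mathcal F$ are replaced by $-W^{\mathsf T}$ and $-\mathcal F^{\mathsf T}$.

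Let $u\in C^1(\overline\D)$ solve $-\Delta u=4|\mathcal F|$ with $u|_\T=0$. The maximum principle gives $|N^{\pm1}|^2\le e^u$, that is, $e^{-u}\le N^*N\le e^u$. In polar coordinates $\zeta=re^{i\theta}$, it follows that $|\partial_r(N^*N)|\le|\partial_ru|$ on $\T$.

On $\T$, condition (a) of RHP1 reads $N^*N_r+iN^*N_\theta=-2\bar\zeta W$, and $iN^*N_\theta$ is Hermitian. Taking Hermitian parts gives $|N_\theta|\le2|W|+\frac12|\partial_ru|$. Integrate over $\Gamma$, and use $\int_\Gamma|\partial_ru|\,d\theta=4\iint_\D\omega|\mathcal F|\,d^2\zeta$, which follows from Green's representation of $u$.
\end{proof}

\begin{proposition}\label{ext}
For $|t|\ge1$ and all $z\in\C$,
\[
|J(t,z)-I|\lesssim\left(\frac{1+(|t|-|z|)_+}{|t|}\right)^{\delta/8}.
\]
\end{proposition}
\begin{proof}
Replacing $J$ by $J(-t,-x,y)$, $J(t,-x,y)^{-1}$ or $J(t,x,-y)$ preserves (\ref{ward}) and Assumption \ref{ass}. So we may suppose that $t\ge1$ and $z=|z|e^{i\theta_0}$, where $\theta_0=\pi-\eta$ and $0\le\eta\le\pi/2$. Put
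\[
d=(1-|z|/t)_+,\qquad\sigma=(d+1/t)^{1/2}.
\]
Since $|z-t|\ge t$ and $t^{-1}\le\sigma^2$, by (\ref{formula}) it suffices to prove
\begin{equation}\label{goal}
|N(1)-I|\lesssim\sigma^{\delta/4}.
\end{equation}
As $N(1)$ is unitary, we may assume $\sigma\le1/10$. For the same reason, Lemma \ref{small} gives $|N(1)-I|\le8\|W\|_*$ with no smallness condition. If $|z|\ge2t$, then $|W|\lesssim t^{-\delta}$ and (\ref{goal}) follows. So let $0.99t\le|z|\le2t$. By (\ref{qdecay}),
\begin{equation}\label{Wb}
|W|\lesssim t\,|1+\zeta|\jp Z^{-1-\delta}.
\end{equation}

\emph{Case 1: $\eta\ge\sigma^{3/4}$.} We apply Lemma \ref{curv}. On $\Gamma$ we have $|Z|\gtrsim t|1+\zeta|$, so (\ref{Wb}) gives $\int_\Gamma|W|\,d\theta\lesssim t^{-\delta}$.

The one-form $\mathcal A=W^*d\zeta-Wd\bar\zeta$ satisfies $d\mathcal A+\mathcal A\wedge\mathcal A=\mathcal F\,d\bar\zeta\wedge d\zeta$. Write $v=v'+iv''$. From $dv=\kappa(d\zeta-\zeta^2d\bar\zeta)$ and $\bar v\,dv-v\,d\bar v=2\kappa(\bar\zeta\,d\zeta-\zeta\,d\bar\zeta)$ we find
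\[
\mathcal A=-t\left[A_x\,dv'+A_y\,dv''+\phi\,(v'dv''-v''dv')\right],
\]
where the initial fields are evaluated at $Z=z-tv$. Compute the curvature in the variable $v$, and then change variables to $Z$. Since $|Z|\le3t$, this gives
\begin{equation}\label{Fb}
|\mathcal F|\,d^2\zeta\lesssim\left(t^2\jp Z^{-2-\delta}+t\jp Z^{-1-\delta}\right)d^2v\lesssim\jp Z^{-2-\delta}\,d^2Z.
\end{equation}
The harmonic measure is
\[
\omega=\frac12-\frac1\pi\arg\frac{1+\zeta}{1-\zeta}=\frac12-\frac1\pi\arctan\frac{v''}{\sqrt{1-|v|^2}}.
\]
If $|Z|\le t\eta/4$, then $v''\ge\eta/4$ and $1-|v|^2\le2(d+|Z|/t)\lesssim\jp Z\sigma^2$. Hence $\omega\lesssim\jp Z^{1/2}\sigma/\eta$. If $|Z|>t\eta/4$, this bound holds trivially, because $\sigma\ge t^{-1/2}$. As $\omega\le1$, we obtain $\omega\lesssim\jp Z^{\delta/2}(\sigma/\eta)^\delta$ everywhere. By (\ref{Fb}),
\[
\iint_\D\omega|\mathcal F|\,d^2\zeta\lesssim(\sigma/\eta)^\delta\le\sigma^{\delta/4},
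\]
and (\ref{goal}) follows.

\emph{Case 2: $\eta<\sigma^{3/4}$.} We estimate $\|W\|_*$. For $|\zeta|\le1/2$ we have $|Z|\gtrsim t$ and $|W|\lesssim t^{-\delta}$. On the annulus $1/2\le|\zeta|\le1$ we use the bi-Lipschitz coordinates $\theta$ and $s=(1-|v|)^{1/2}=(1-r)/\sqrt{1+r^2}$, measuring angles modulo $2\pi$. There
\[
|Z|\gtrsim t|s^2-d|+t|\theta-\theta_0|,\qquad|1+\zeta|\lesssim\sigma^{3/4}+|s^2-d|^{1/2}+|\theta-\theta_0|.
\]
Set $a_1=\jp{t(s^2-d)}$, $a_2=\jp{t(\theta-\theta_0)}$ and $b=(1+\delta)/2$. Then (\ref{Wb}) gives
\[
|W|\lesssim t\sigma^{3/4}a_1^{-b}a_2^{-b}+t^{1/2}a_1^{-\delta/2}a_2^{-b}+a_2^{-\delta/2}.
\]
Since $|s^2-d|$ dominates both $\sqrt d\,|s-\sqrt d|$ and $|s-\sqrt d|^2$, we have $a_1\gtrsim\jp{t\sigma(s-\sqrt d)}$.

In the contribution of the annulus to $\|W\|_*$, it suffices, up to a factor $2$, to take the supremum over points of the annulus. For two such points, $|\zeta-\zeta'|\gtrsim|s-s'|^{1/2}|\theta-\theta'|^{1/2}$. The integral then splits into one-dimensional integrals over bounded intervals. These satisfy, uniformly in $\tau_0$ and $\tau_1$,
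\[
\int\jp{R(\tau-\tau_0)}^{-\gamma}|\tau-\tau_1|^{-1/2}d\tau\lesssim R^{-\min(\gamma,1/2)},\qquad R\ge1,\quad0\le\gamma\ne\tfrac12.
\]
Using $t\sigma\ge t^{1/2}\ge\sigma^{-1}$, we conclude that
\[
\|W\|_*\lesssim t\sigma^{3/4}(t\sigma)^{-1/2}t^{-1/2}+(t\sigma)^{-\delta/2}+t^{-\delta/2}\lesssim\sigma^{1/4}+\sigma^{\delta/2}.
\]
This proves (\ref{goal}).
\end{proof}

\section{Long time asymptotics for the Ward equation}

\begin{theorem}\label{thm2}
Let $(J_0,J_1)$ satisfy Assumption \ref{ass}, and let $J$ be the global solution of (\ref{ward})--(\ref{data}). Let $\mathcal Z=\{\zeta_j\}$ be the discrete spectrum, which is at most countable. Let $S_j$ be the nonconstant rational Ward soliton given by RHP2 at $\zeta_j$, with velocity $v_j=2\zeta_j/(1+|\zeta_j|^2)$. For $0<c<1$ define the finite superposition
\[
J^c_{sol}=I+\sum_{|v_j|\le c}(S_j-I).
\]
\begin{itemize}
\item[(a)] For each $c$, as $|t|\to\infty$,
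\begin{equation}\label{main}
\|J-J^c_{sol}\|_{L^\infty(|z|\le c|t|)}+\|\nabla(J-J^c_{sol})\|_{L^2(|z|\le c|t|)}=\mathcal O(|t|^{-\delta}).
\end{equation}
\item[(b)] There is a constant $C$, independent of $c$, such that
\[
\limsup_{|t|\to\infty}\|J-J^c_{sol}\|_{L^\infty(\R^2)}\le C(1-c)^{\delta/8}.
\]
In particular, if $\mathcal Z$ is finite, then $J-I-\sum_j(S_j-I)\to0$ uniformly on $\R^2$.
\item[(c)] $\sum_j\mathcal E(S_j)\le\mathcal E(J)$.
\end{itemize}
\end{theorem}
\begin{proof}
The stated properties of $S_j$ are contained in Propositions \ref{model}--\ref{rat}.

(a) Cover the compact set $\{|v|\le c\}$ by finitely many discs $|v-v_*|<\epsilon_*$ with $|v_*|\le c$, where $\epsilon_*$ is as in Section 5.1. On $\mathcal S_*(t)$, Proposition \ref{cone} approximates $J$ by $S_*$. This is $S_j$ if $\zeta_*=\zeta_j$, and it is $I$ if $\zeta_*\notin\mathcal Z$. Every other soliton in $J^c_{sol}$ has $|v_j-v_*|\ge2\epsilon_*$. By Proposition \ref{local}(a), it satisfies $S_j-I=\mathcal O(|t|^{-\delta})$ and $\nabla S_j=\mathcal O(|t|^{-1-\delta})$ on $\mathcal S_*(t)$. Summing over the cover gives (\ref{main}).

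(b) Choose $c'\in(c,1)$ such that no $|v_j|$ lies in $(c,c']$. Then $J^{c'}_{sol}=J^c_{sol}$, and (a) applies on $|z|\le c'|t|$. On $|z|\ge c'|t|$, Proposition \ref{local}(a) shows that $J^c_{sol}\to I$ uniformly, while Proposition \ref{ext} gives $|J-I|\lesssim(1-c+1/|t|)^{\delta/8}$.

(c) By Propositions \ref{local}(a) and \ref{cone}, for small $\epsilon>0$ the energy of $J$ in $|z-tv_j|\le\epsilon|t|$ tends to $\mathcal E(S_j)$. For any finite set of indices, these discs are disjoint when $\epsilon$ is small.
\end{proof}

\begin{remark}
The same solitons $S_j$ appear as $t\to-\infty$ and as $t\to+\infty$. Thus neither radiation nor solitons of other velocities produce any shift, in contrast with \cite{BJM,WCF}. For pure multi-solitons with simple poles this was observed in \cite{Ward88}. When $\zeta_j$ is a multiple pole, $S_j$ need not be a travelling wave. It may be a cluster of interacting lumps with a common velocity, as in \cite{Ward95,Io}.
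\end{remark}

\begin{remark}
The rate in (\ref{main}) cannot be improved. The matrix $J=\operatorname{diag}(e^{iu},e^{-iu})$ solves (\ref{ward}) whenever $u$ is a real free wave. In this case $m$ is the exponential of a function holomorphic in $\zeta\in\D$, so $\mathcal Z$ is empty. For $u|_{t=0}=0$ and $u_t|_{t=0}=\jp z^{-1-\delta}$, Poisson's formula gives
\[
u(t,0)=\int_0^t\frac{\jp r^{-1-\delta}\,r\,dr}{\sqrt{t^2-r^2}}\asymp t^{-\delta}.
\]
\end{remark}

\begin{remark}
By (\ref{main}), the energy $\mathcal E(J)-\sum_j\mathcal E(S_j)$ leaves every timelike cone. Proposition \ref{ext} controls the amplitude of this radiation, with an exponent that we have not tried to optimize. We do not prove that the radiation converges to a free wave in the energy norm.
\end{remark}

\end{document}
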